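\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rema}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\BY}{\mathbb{Y}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\dd}{\mathbf{d}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\Av}{Av}
\DeclareMathOperator{\Tr}{Tr}

\title{\bf Unitary full field algebras from crossing symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
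We prove that the crossing equations for four-point functions suffice to
construct a unitary two-dimensional conformal field theory in genus zero.
Given a unitary operator product expansion with Virasoro symmetry, discrete
spectrum and crossing symmetric four-point functions, we construct all
$n$-point functions and prove that the expansion converges in every system
of disjoint discs. When the partition function is finite, the result is a
conformal full field algebra in the sense of Huang and Kong. We also prove
that the fields satisfy the Wightman axioms. No rationality, cofiniteness or
growth condition on the structure constants is assumed. The main step bounds
the structure constants by combining the positivity of a four-point function
in two channels with the quantum energy inequality.
\end{abstract}

\setcounter{section}{-1}
\section{Introduction}

This paper solves the problem of constructing all genus-zero correlation
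functions of a two-dimensional conformal field theory from an operator
product expansion with the following properties: (i) The space of states
carries two commuting representations of the Virasoro algebra, has a unique
vacuum, and is finite-dimensional below each energy. (ii) The expansion is
unitary. (iii) The four-point functions converge and are crossing symmetric.
The precise conditions are in Definition \ref{def}. None of them involves
more than four points.

The conformal bootstrap of Ferrara, Grillo and Gatto \cite{FGG}, Polyakov
\cite{Po} and Belavin, Polyakov and Zamolodchikov \cite{BPZ} rests on the
hypothesis that a solution of the four-point crossing equations defines a
theory. The sewing arguments of Sonoda \cite{So} and Moore and Seiberg
\cite{MS} explain why different expansions of an $n$-point function should
agree, but they take convergence for granted. The convergence theorem of
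\cite{PRER} starts from correlation functions which already exist. The
difficulty is that a four-point function is a single sum, with four external
states fixed, whereas a five-point function is a double sum. To control it
one needs estimates uniform in the external states, and the crossing
equations do not visibly provide any.

In \cite{HK}, Huang and Kong introduced full field algebras, whose axioms
involve all $n$-point functions. They proved that associativity and skew
symmetry imply these axioms when the chiral algebras satisfy finiteness and
reductivity conditions \cite[Theorem 2.11]{HK}. Moriwaki formulated the
four-point axioms in general \cite{Mo1} and proved the consistency of the
higher expansions for locally $C_1$-cofinite theories \cite{Mo2}. Adamo,
Moriwaki and Tanimoto \cite{AMT} obtained the Osterwalder--Schrader axioms
for unitary theories, assuming local $C_1$-cofiniteness, polynomial energy
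bounds and a polynomial bound on the density of the spectrum. In these works
convergence comes from differential equations, as in \cite{H}. A generic
theory with central charge greater than $1$ is expected to have only the
Virasoro algebra as its chiral algebra (see, for example, \cite{Ma}). Its
nonvacuum modules are then Verma modules, which are not $C_1$-cofinite, and
these differential equations are not available.

In \cite{KQR}, Kravchuk, Qiao and Rychkov derived the Wightman axioms for
four-point functions from Euclidean axioms in any dimension, and left open the
case of more points. Adve \cite{Ad} proved a converse theorem for the
analogous crossing equations satisfied by automorphic forms on compact
hyperbolic orbifolds. In the chiral setting, Henriques and Tener \cite{HT2}
obtained bounded operators with point insertions from a conformal net, and
Moriwaki \cite{Mo3} studied an action of a disc operad related to the
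Heisenberg vertex algebra. To our knowledge, the existence of five-point
functions has not previously been deduced from (i)--(iii).

Here we prove that (i)--(iii) imply polynomial energy bounds (Theorem
\ref{energy}), that all $n$-point functions exist and define bounded
multilinear maps on Hilbert space for disjoint discs (Theorem \ref{discs}),
and that these maps compose correctly (Theorem \ref{main}). If the partition
function is finite, they form a conformal full field algebra. Finiteness of
the partition function is used only to avoid grouping terms in a series. We
also obtain the Wightman axioms (Theorem \ref{wightman}). We make no claim
about positive genus, and the proof is specific to two dimensions.

Our main estimate resembles a construction in \cite{HK}. Huang and Kong define
their pairing of intertwining operators by pairing two vectors of the form
$\mathcal{Y}(w_1,z)w_2$ and expanding the result in the crossed channel. We
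apply a similar operation to the full vertex operator itself, where unitarity
turns it into an inequality. It bounds the structure constants up to energy
$E$ by those up to energy $E/2$, provided that an extremal product of two
fields has much of its norm below $E/2$. We prove the latter by integrating
the stress tensor around a half disc and applying the inequality of Fewster
and Hollands \cite{FH} on both parts of its boundary. We then use another
construction of Huang and Kong, the splitting of $z$ and $\bar z$ into
independent variables, to continue products of vertex operators
analytically. The idea that positivity in two channels makes light states
dominate is due to Hartman, Keller and Stoica \cite{HKS}; see \cite{KS} for
four-point functions. Our contour was suggested by the pillow geometry of
\cite{MSZ}. An induction on scales for fourth moments appears in \cite{Ad},
and energy bounds are obtained by squaring in \cite{CT}.

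Section 1 contains the definitions and the energy inequality. In Section 2
we bound the full vertex operators. In Section 3 we construct the full field
algebra, and in Section 4 the Wightman fields.

\section{Definitions and first consequences}

For an $\R\times\R$-graded space $F=\coprod F_{(h,\bar h)}$, let
$\overline F=\prod F_{(h,\bar h)}$ and let $P_{h,\bar h}$ be the projections.
Let $\dd$ act on $F_{(h,\bar h)}$ by the total weight $h+\bar h$. We write
$F_{\le E}$ for the sum of the subspaces of total weight at most $E$, and
$P_{\le E}$ for the projection onto it. When $h-\bar h\in\Z$, the expression
$z^h\bar z^{\bar h}$ means $|z|^{2\bar h}z^{h-\bar h}$. The open unit disc is
$\D$.

\begin{defn}\label{def}
A \emph{unitary full vertex operator algebra} is an $\R\times\R$-graded
complex vector space $F$ with elements $\one$, $\omega^L\in F_{(2,0)}$,
$\omega^R\in F_{(0,2)}$, a symmetric bilinear form $(\cdot,\cdot)$, an
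antilinear involution $\Theta$, and maps
\[
\BY(u;z)=\sum_{l,r\in\R}\BY_{l,r}(u)z^{-l-1}\bar z^{-r-1}:F\to\overline F,
\qquad z\in\C^\times,
\]
linear in $u\in F$. For $u\in F_{(h,\bar h)}$, the operator $\BY_{l,r}(u)$ on
$F$ has weights $(h-l-1,\bar h-r-1)$. The axioms are as follows.
\begin{enumerate}
\item \emph{Discrete spectrum}: $F_{(h,\bar h)}=0$ unless $h,\bar h\ge0$ and
$h-\bar h\in\Z$. Moreover $F_{(0,0)}=\C\one$, and $\dim F_{\le E}<\infty$ for
all $E$.

\item \emph{Conformal symmetry}: $\BY(\omega^L;z)=\sum L^L(n)z^{-n-2}$ and
$\BY(\omega^R;z)=\sum L^R(n)\bar z^{-n-2}$ define commuting representations
of the Virasoro algebra, of central charges $c^L$ and $c^R$. The operators
$L^L(0)$ and $L^R(0)$ give the grading, and
\[
\BY(L^L(-1)u;z)=\partial_z\BY(u;z),\qquad
\BY(L^R(-1)u;z)=\partial_{\bar z}\BY(u;z).
\]

\item \emph{Vacuum}: $\BY(\one;z)=I_F$ and $\BY(u;z)\one=e^{T(z)}u$, where
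$T(z)=zL^L(-1)+\bar zL^R(-1)$.

\item \emph{Unitarity}: $\Theta$ fixes $\one,\omega^L,\omega^R$, and
$\Theta\BY_{l,r}(u)=\BY_{l,r}(\Theta u)\Theta$. The form
$\langle u,v\rangle=(\Theta u,v)$ is Hermitian and positive definite,
$\langle\one,\one\rangle=1$, and for $u\in F_{(h,\bar h)}$,
\begin{equation}\label{inv}
(\BY(u;z)v,w)=(-1)^{h-\bar h}z^{-2h}\bar z^{-2\bar h}
\bigl(v,\BY(e^{zL^L(1)+\bar zL^R(1)}u;z^{-1})w\bigr).
\end{equation}

\item \emph{Crossing symmetry}: For $w,u_1,u_2,v\in F$, there is a real
analytic function $G(z_1,z_2)$ of distinct $z_1,z_2\in\C^\times$ to which the
series
\begin{gather*}
\sum_{h,\bar h}(w,\BY(u_1;z_1)P_{h,\bar h}\BY(u_2;z_2)v),\qquad
\sum_{h,\bar h}(w,\BY(u_2;z_2)P_{h,\bar h}\BY(u_1;z_1)v),\\
\sum_{h,\bar h}(w,\BY(P_{h,\bar h}\BY(u_1;z_1-z_2)u_2;z_2)v)
\end{gather*}
converge absolutely for $|z_1|>|z_2|$, for $|z_2|>|z_1|$ and for
$|z_2|>|z_1-z_2|$, respectively.
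\end{enumerate}
\end{defn}

Up to conventions, this is the notion studied in \cite{Mo1} and \cite{AMT}.
Our $\BY(u;z)$ is written $\BY(u;z,\bar z)$ in \cite{HK}. We fix such an $F$
throughout and put $c=c^L+c^R$.

To make $F$ a \emph{conformal full field algebra}
\cite[Definitions 1.1, 1.7 and 1.19]{HK} with full vertex operator map $\BY$,
one has to give $\overline F$-valued maps $m_n(u_1,\dots,u_n;z_1,\dots,z_n)$
for all $n\ge1$, multilinear in the $u_j$ and smooth in the distinct points
$z_j\in\C$. They must be symmetric in the pairs $(u_j,z_j)$, covariant under
dilations and unchanged by an insertion of $\one$, with $m_1(u;0)=u$ and
$m_2(u,v;z,0)=\BY(u;z)v$. The essential axiom is the \emph{convergence
property}. For $j=1,\dots,k$, let $u^{(j)}$ and $z^{(j)}$ be $l_j$-tuples of
vectors and of distinct points, and let $\Psi_j=m_{l_j}(u^{(j)};z^{(j)})$.
Suppose that
\begin{equation}\label{sep}
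|z^{(j)}_p|+|z^{(j')}_{p'}|<|a_j-a_{j'}|\qquad
\text{for $j\ne j'$ and all $p,p'$.}
\end{equation}
Then one requires, with absolute convergence after pairing with any $w\in F$,
\begin{multline}\label{conv}
\sum m_k(P_{h_1,\bar h_1}\Psi_1,\dots,P_{h_k,\bar h_k}\Psi_k;a_1,\dots,a_k)\\
=m_{l_1+\dots+l_k}(u^{(1)},\dots,u^{(k)};z^{(1)}+a_1,\dots,z^{(k)}+a_k).
\end{multline}

We record some standard consequences of Definition \ref{def}. Taking
$u_1=\omega^L$ in the last axiom and deforming contours, as in
\cite[Proposition 1.20]{HK}, gives
\begin{equation}\label{comm}
[L^L(n),\BY(u;z)]=\sum_{j\ge0}\binom{n+1}{j}z^{n+1-j}\BY(L^L(j-1)u;z),
\end{equation}
and similarly for $L^R(n)$ and $\bar z$. For $v=\one$, the third series is the
finite sum $(w,e^{T(z_2)}\BY(u_1;z_1-z_2)u_2)$, which therefore equals $G$
everywhere. Since $G$ is symmetric in $(u_1,z_1)$ and $(u_2,z_2)$,
\begin{equation}\label{skew}
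\BY(u;z)v=e^{T(z)}\BY(v;-z)u.
\end{equation}

Let $\HH\subset\overline F$ be the Hilbert completion of $F$. By (\ref{inv}),
both Virasoro representations are unitary. They satisfy the linear energy
bounds \cite{GW}
\begin{equation}\label{linear}
\|L^L(n)v\|,\ \|L^R(n)v\|\le C_n\|(1+\dd)v\|,
\end{equation}
where $C_n$ depends only on $n$ and the central charges. In particular,
$T(b)^*=\bar bL^L(1)+bL^R(1)$ preserves $F_{\le E}$, and $e^{T(b)^*}$ has norm
at most $e^{2C_1|b|(E+1)}$ there. Decomposing a vector according to the
integer part of $\dd$, we see that for each $0<s<1$,
\begin{equation}\label{small}
e^{T(b)^*}s^{\dd}\ \text{ is bounded, uniformly for $|b|$ sufficiently small.}
\end{equation}

Next we introduce local coordinates; see \cite[Chapter 6]{FB}. The group of
germs of conformal maps fixing $0$ has a representation $R$ on $F$, preserving
each $F_{\le E}$, in which the flow of $\alpha z^{n+1}\partial_z$ ($n\ge0$) is
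generated by $\alpha L^L(n)+\bar\alpha L^R(n)$. By the estimate above, for
every M\"obius map $f$ fixing $0$ there is a constant $C$ with
\begin{equation}\label{mobius}
\|R(f)v\|\le C^{E+1}\|v\|\qquad(v\in F_{\le E}).
\end{equation}

An \emph{insertion} at a point $p$ of the Riemann sphere is a pair $[u,g]$,
where $u\in F$ and $g$ is a germ of a conformal map with $g(0)=p$, subject to
$[R(f)u,g]=[u,g\circ f]$. For $z\in\C$, we write $[u,z]$ for
$[u,t\mapsto z+t]$ and put $\BY([u,z])=\BY(u;z)$. Let
\[
\sigma(z)=\bar z,\qquad J(z)=1/z,\qquad\iota(z)=1/\bar z.
\]
A conformal map $f$ acts on insertions by $f[u,g]=[u,f\circ g]$, and an
anticonformal one by $f[u,g]=[\Theta u,f\circ g\circ\sigma]$. In this notation
(\ref{inv}) becomes
\begin{equation}\label{adj}
(\BY(x)v,w)=(v,\BY(Jx)w),\qquad
\langle\BY(x)v,w\rangle=\langle v,\BY(\iota x)w\rangle.
\end{equation}
For a holomorphic vector field $\xi=\sum_{j\ge0}\xi_j(z-p)^j\partial_z$, put
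\[
\delta_\xi[u,p]=\Bigl[\sum_{j\ge0}
\bigl(\xi_jL^L(j-1)+\bar\xi_jL^R(j-1)\bigr)u,\ p\Bigr].
\]
This operation does not depend on the coordinate.

\begin{prop}\label{four}
There is a multilinear function $S$ of four insertions at distinct points,
real analytic in the points, such that
$S([w,J],[u_1,z_1],[u_2,z_2],[v,0])=G(z_1,z_2)$ and:
\begin{enumerate}
\item $S$ is symmetric.
\item $S$ is invariant under M\"obius maps, and is conjugated by $\sigma$.
\item If one insertion $x$ is moved by conformal maps with velocity $\xi$,
the derivative of $S$ is obtained by replacing $x$ with $\delta_\xi x$.
\end{enumerate}
\end{prop}

\begin{proof}
By the grading, the prescribed values are invariant under $z\mapsto az$. They
therefore extend uniquely to a M\"obius invariant function, which is
conjugated by $\sigma$ because of the properties of $\Theta$. By real
analyticity, symmetries can be checked on open sets. The first two series in
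the crossing axiom give the transposition $(23)$. Applying (\ref{adj}) twice
to each term of the first series gives $(14)(23)$. By (\ref{skew}), the terms
of the third series are
\[
\bigl(e^{z_2L^L(1)+\bar z_2L^R(1)}w,\
\BY(v;-z_2)P_{h,\bar h}\BY(u_1;z_1-z_2)u_2\bigr).
\]
This is the first series for the insertions translated by $-z_2$, with the
last three permuted cyclically. These permutations generate the symmetric
group. The third assertion holds for the second insertion by Axiom 2, and for
the others by symmetry.
\end{proof}

Inserting $\one$ gives a function of three insertions with the same
properties, with $S([w,J],[u,z],[v,0])=(w,\BY(u;z)v)$.

For a pair $x=([u,z],[v,0])$ with $0<|z|<1$, put $m(x)=\BY(u;z)v$. By
(\ref{adj}) and the convergence in Axiom 5, we have $m(x)\in\HH$, and for two
such pairs
\begin{equation}\label{pairing}
\langle m(y),m(x)\rangle=S(\iota y,x).
\end{equation}
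By (\ref{comm}), for $\xi=\alpha z^{k+1}\partial_z$ with $k\in\N$,
\begin{equation}\label{ward}
(\alpha L^L(k)+\bar\alpha L^R(k))m(x)=\sum_jm(\dots,\delta_\xi x_j,\dots).
\end{equation}

Let $S$ be a function of any number of insertions with the properties in
Proposition \ref{four}. Given insertions $x_j$ at points $p_j$, there is a
unique meromorphic quadratic differential $W(z)\,dz^2$, holomorphic away from
the $p_j$, such that
\begin{equation}\label{stress}
\re\Res_{p_j}(\xi W)=\re S(\dots,\delta_\xi x_j,\dots)
\end{equation}
for all $j$ and all $\xi$ holomorphic near $p_j$. To see this, take a M\"obius
coordinate in which the $p_j$ are finite. Then (\ref{stress}) prescribes the
polar parts of $W$. By M\"obius invariance, their sum is $O(z^{-4})$ at
infinity. We call $W$ the \emph{stress tensor} of the insertions. By
uniqueness, it transforms as a quadratic differential under M\"obius maps, and
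in the conjugate way under $\sigma$ and $\iota$.

We write $\Av f=\frac1{2\pi}\int_0^{2\pi}f\,d\theta$ for the mean of a function
on the circle $z=e^{i\theta}$, and $f'=df/d\theta$.

\begin{lemma}[Energy inequality]\label{qei}
Let $S$ be a function of $2n$ insertions with the properties in Proposition
\ref{four}. Let $m$ be an $\HH$-valued multilinear function of insertions at
$n$ fixed points of $\D$, satisfying {\rm(\ref{pairing})} and
{\rm(\ref{ward})}. Let $\Psi=m(x)$, and let $W$ be the stress tensor of
$(\iota x,x)$. Then $z^2W$ is real on the unit circle,
$\Av(z^2W)=\langle\Psi,\dd\Psi\rangle$, and for every strictly positive
Lipschitz function $f$,
\begin{equation}\label{qei1}
\Av(fz^2W)\ge-\frac c{24}\Av(f'^2/f)\,\|\Psi\|^2.
\end{equation}
\end{lemma}

\begin{proof}
Reality follows from the invariance of $(\iota x,x)$ under $\iota$. By
(\ref{ward}), $\dd\Psi\in\HH$, so by (\ref{linear}) every Virasoro operator
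applied to $P_{\le E}\Psi$ converges in $\HH$ as $E\to\infty$. Sum
(\ref{stress}) over the points in $\D$, with $\xi=\alpha z^{k+1}\partial_z$.
Since $\alpha$ is arbitrary, (\ref{pairing}) and (\ref{ward}) give
\begin{equation}\label{modes}
\Av(z^{k+2}W)=\langle\Psi,(L^L(k)+L^R(-k))\Psi\rangle
\end{equation}
for $k\ge0$. Conjugation gives it for $k<0$.

We recall the inequality of \cite{FH}, in its form on the circle. A unitary
highest weight Virasoro module of central charge $c_0$ integrates to a
projective representation of the diffeomorphism group \cite{GW}. Let
$f=\sum f_kz^k$ be a positive trigonometric polynomial, and let
$\tau=1/\Av(1/f)$. The Schwarzian transformation law for a diffeomorphism with
derivative $\tau/f$ shows that $\sum f_kL(k)$ is unitarily equivalent to
\[
\tau L(0)+\frac{c_0}{24}\bigl(\Av f-\tau-\Av(f'^2/f)\bigr).
\]
As $L(0)\ge0$ and $\tau\le\Av f$, it is bounded below by
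$-\frac{c_0}{24}\Av(f'^2/f)$. For each of the two Virasoro algebras, $F$ is an
orthogonal sum of such modules. So (\ref{modes}) gives (\ref{qei1}) for
trigonometric polynomials. The Fej\'er means of a Lipschitz function converge
uniformly, and their derivatives converge in $L^2$. This gives the general
case.
\end{proof}

\section{Crossing symmetry and energy bounds}

Let $0<\rho\le\frac12$ and $\lambda=2\rho/(1+\rho^2)$. For $a\in F$, put
$x(a)=[\rho^{\dd}a,i\rho]$ and
\[
Q(a)=S\bigl(x(a),\sigma x(a),\iota x(a),\iota\sigma x(a)\bigr).
\]
The four points $\pm i\rho$, $\pm i/\rho$ are symmetric in the unit circle and
in the real axis. The M\"obius maps
\[
\gamma(z)=i\,\frac{z-i\rho}{1+i\rho z},\qquad
\kappa(z)=\frac{z-i\rho}{z+i\rho}
\]
send $i\rho$ to $0$ and satisfy $\gamma\iota=\iota\gamma$ and
$\kappa\sigma=\iota\kappa$. Let $\Phi(b,a)=m(\gamma\sigma x(b),\gamma x(a))$.
Since $\gamma(-i\rho)=\lambda$, we have
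\begin{equation}\label{Phi}
\Phi(b,a)=\BY(R(f_1)\Theta b;\lambda)R(f_2)a
\end{equation}
for M\"obius maps $f_1,f_2$ which fix $0$ and depend only on $\rho$. By
(\ref{pairing}), $Q(a)$ is a squared norm in two ways:
\begin{equation}\label{two}
Q(a)=\|\Phi(a,a)\|^2=\|m(\kappa\iota x(a),\kappa x(a))\|^2.
\end{equation}

\begin{lemma}\label{light}
There is a constant $C_*$, depending only on the central charges, with the
following property. Let $0<\rho\le\frac12$ and $E\ge0$, let $a$ maximize $Q$
on the unit sphere of $F_{\le E}$, and let $\Phi=\Phi(a,a)$. Then
\[
\langle\Phi,\dd\Phi\rangle\le C_*(\rho E+1)\|\Phi\|^2.
\]
\end{lemma}

\begin{proof}
In this proof, $C$ denotes constants depending only on the central charges.
Let $W$ be the stress tensor of the four insertions in $Q(a)$. By their
symmetry,
\begin{equation}\label{Wsym}
W(\bar z)=\overline{W(z)},\qquad W(1/z)=z^4W(z).
\end{equation}
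We estimate in two ways the residue of $\xi W$ at $i\rho$, where
\[
\xi(z)=(z^2+\rho^2)\Bigl(\frac z2-i\Bigr).
\]

First we use the maximality of $a$. By Proposition \ref{four}, the four terms
in the derivative of $Q$ at $a$ in a direction $b\in F_{\le E}$ have the same
real part. Since $Q$ is homogeneous of degree $4$, the Lagrange multiplier
rule gives
\[
\re S\bigl(x(b),\sigma x(a),\iota x(a),\iota\sigma x(a)\bigr)
=Q(a)\re\langle a,b\rangle.
\]
Now $\xi(i\rho+t)=\rho(2-\rho)t+i(\frac32\rho-1)t^2+\frac12t^3$. Hence
$\delta_\xi x(a)=x(Xa)$, where $X$ is a combination of the $L^L(n)$ and
$L^R(n)$, $n=0,1,2$, with coefficients of modulus at most $2\rho$. This
operator preserves $F_{\le E}$. By (\ref{stress}) and (\ref{linear}),
\begin{equation}\label{upper}
\re\Res_{i\rho}(\xi W)\le C\rho(E+1)Q(a).
\end{equation}

Next we integrate $\xi W$ around the upper half of $\D$, in which $i\rho$ is
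the only pole. On the real axis $W$ is real, and on the circle $z^2W$ is real.
Therefore $\re\Res_{i\rho}(\xi W)=I_1+I_2$, where
\[
I_1=\frac1{2\pi}\int_0^\pi\re(\xi/z)\,z^2W\,d\theta,\qquad
I_2=-\frac1{2\pi}\int_{-1}^1(t^2+\rho^2)W(t)\,dt.
\]
By (\ref{Wsym}), these can be written as integrals over the whole circle and
the whole line:
\begin{align*}
I_1&=\tfrac12\Av(fz^2W),&
f&=\tfrac12\cos2\theta+(1-\rho^2)|\sin\theta|+\tfrac12\rho^2,\\
I_2&=-\frac1{4\pi}\int_\R gW\,dt,&
g&=\min(t^2+\rho^2,\,1+\rho^2t^2).
\end{align*}

The function $f$ is concave in $|\sin\theta|$, so
$f\ge\frac12(1-\rho^2)\ge\frac38$. In the coordinate $y=\gamma(z)$ we have
$I_1=\frac12\Av(\tilde fy^2\widetilde W)$, where $\widetilde W$ is the
transformed stress tensor and $\tilde f=f\,|d\gamma/dz|$. Since
$\rho\le\frac12$, we have $|d\gamma/dz|\ge\frac13$ on the circle. Thus
$\tilde f\ge\frac18$, and the Lipschitz constant of $\tilde f$ is bounded
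independently of $\rho$. Lemma \ref{qei}, applied to $\Phi$ and
$\tilde f-\frac1{16}$, gives
\begin{equation}\label{I1}
I_1\ge\tfrac1{32}\langle\Phi,\dd\Phi\rangle-CQ(a).
\end{equation}

For $I_2$ we use the coordinate $y=\kappa(t)=e^{i\vartheta}$, in which
$d\vartheta/dt=2\rho/(t^2+\rho^2)$ and
$W\,dt^2=-y^2\widehat W\,d\vartheta^2$. Then
$I_2=\frac12\Av(\hat gy^2\widehat W)$, with $\hat g=g\,d\vartheta/dt$. For
$|t|\le1$ we have $\hat g=2\rho$. For $s=1/t\in[-1,1]$ we have
\[
\hat g=2\rho\,\frac{s^2+\rho^2}{1+\rho^2s^2},\qquad
\Bigl|\frac{d\vartheta}{ds}\Bigr|=\frac{2\rho}{1+\rho^2s^2}.
\]
So $\hat g$ is positive and Lipschitz, and
\[
\int_0^{2\pi}\frac{\hat g'^2}{\hat g}\,d\vartheta
=\int_{-1}^1\frac{4s^2(1-\rho^4)^2}{(s^2+\rho^2)(1+\rho^2s^2)^2}\,ds\le8.
\]
Lemma \ref{qei}, applied to the second vector in (\ref{two}), gives
$I_2\ge-CQ(a)$. Together with (\ref{upper}) and (\ref{I1}), this proves the
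lemma.
\end{proof}

We now fix $\rho$ with $C_*\rho\le\frac18$. This also fixes $\lambda$.

\begin{prop}\label{exp}
There are $0<\delta<1$ and $K_0$ such that
\[
\|\BY(\delta^{\dd}u;\lambda)\delta^{\dd}v\|\le K_0\|u\|\,\|v\|
\qquad(u,v\in F).
\]
\end{prop}

\begin{proof}
Let $M(E)$ be the maximum of $\|\BY(u;\lambda)v\|$ over unit vectors
$u,v\in F_{\le E}$. Then $1\le M(E)<\infty$. We write $A\lesssim B$ if
$A\le C^{E+1}B$ with $C$ independent of $E$.

Let $E\ge E_0=\max(1,8C_*)$, and take $\Phi$ as in Lemma \ref{light}. By
(\ref{Phi}), (\ref{mobius}) and polarization, $M(E)\lesssim\|\Phi\|$. Also
$\Phi=\BY(u;\lambda)v$ with $u,v\in F_{\le E}$ of norm $\lesssim1$. By the
lemma, $\langle\Phi,\dd\Phi\rangle\le\frac E4\|\Phi\|^2$, and so
$\|P_{\le E/2}\Phi\|^2\ge\frac12\|\Phi\|^2$. Hence there is a unit vector
$w\in F_{\le E/2}$ with
\[
M(E)\lesssim|(w,\Phi)|=|S([w,J],[u,\lambda],[v,0])|.
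\]

Put $\mu=\sqrt{1-\lambda^2}$, and apply the M\"obius map sending
$\infty,\lambda,0$ to $\mu,\infty,0$. The last expression becomes
$|(u',\BY(w';\mu)v')|$, where $u',v'\in F_{\le E}$ and $w'\in F_{\le E/2}$
have norms $\lesssim1$ by (\ref{mobius}). Thus
\[
M(E)^2\lesssim\|\BY(w';\mu)v'\|^2
=S\bigl(\iota[v',0],\iota[w',\mu],[w',\mu],[v',0]\bigr).
\]

We read this pairing in the crossed channel. The map
$z\mapsto(1-\mu z)/\lambda$ sends $\infty,0,\mu,1/\mu$ to
$\infty,1/\lambda,\lambda,0$. By Proposition \ref{four} and (\ref{pairing}),
the right-hand side is therefore
\[
\langle\BY(v_1;\lambda)v_2,\BY(w_1;\lambda)w_2\rangle,
\]
where $v_1,v_2\in F_{\le E}$ and $w_1,w_2\in F_{\le E/2}$ have norms
$\lesssim1$. We obtain $M(E)^2\lesssim M(E)M(E/2)$. So
$M(E)\le C^{2E}M(E/2)$ for $E\ge E_0$, with some $C\ge1$, and by iteration
$M(E)\le C^{4E}M(E_0)$ for all $E$.

Take $\delta<C^{-4}$. Decomposing $u$ and $v$ according to the integer part of
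$\dd$ and summing a geometric series proves the proposition.
\end{proof}

Proposition \ref{exp} only controls products of fields at very different
distances from the origin. A second use of the crossed channel removes this
restriction.

\begin{thm}\label{energy}
There are constants $A$ and $K$ such that, for all $u\in F$ and
$0<\epsilon\le\frac12$,
\[
\|e^{-\epsilon\dd}\,\BY(\epsilon^{A\dd}u;1)\,e^{-\epsilon\dd}\|\le K\|u\|.
\]
\end{thm}

\begin{proof}
Let $B(\alpha,\beta,r)\in[0,\infty]$ be the supremum of
\[
|\langle b,e^{-\alpha\dd}\BY(r^{\dd}u;1)e^{-\beta\dd}a\rangle|
\]
over unit vectors $a,b,u\in F$. It decreases in $\alpha,\beta$ and increases
in $r$. By the three lines theorem, it is logarithmically convex in
$(\alpha,\beta)$. By Proposition \ref{exp} and the identity
\begin{equation}\label{scale}
s^{\dd}\BY(u;z)s^{-\dd}=\BY(s^{\dd}u;sz),
\end{equation}
$B(\epsilon_0,\epsilon_0,r_0)$ is finite for some $\epsilon_0\ge1$ and all
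small $r_0<1$.

By (\ref{inv}), the adjoint of $\BY(u;1)$ as a form is $\BY(u^\dagger;1)$,
where $u^\dagger=e^{T(1)^*}(-1)^{L^L(0)-L^R(0)}\Theta u$. We have
$e^{T(1)^*}r^{\dd}=(2r)^{\dd}e^{T(2r)^*}2^{-\dd}$. So by (\ref{small}) we can
fix $r_0$ and $C\ge1$ such that, for $r\le r_0$,
\begin{equation}\label{dagger}
\|(2r)^{-\dd}(r^{\dd}u)^\dagger\|\le C\|u\|,\qquad
B(\beta,\alpha,r)\le CB(\alpha,\beta,2r).
\end{equation}

Let $r\le\min(r_0,\epsilon)$. Put $y=\lambda r<1$ and $e^{2\eta}=1+y$, so that
$\eta\le\epsilon/2$. For unit vectors $a,u\in F$, let
$w=(\delta r/4)^{\dd}u$. By (\ref{scale}) and crossing symmetry at $z_1=1+y$,
$z_2=1$,
\[
\|e^{-\eta\dd}\BY(w;1)e^{-\epsilon\dd}a\|^2
=\sum_{h,\bar h}\langle e^{-2\eta\dd}a,\,
e^{-\epsilon\dd}\BY(P_{h,\bar h}\psi;1)e^{-\epsilon\dd}a\rangle,
\]
where $\psi=\BY((1+y)^{\dd}w^\dagger;y)w$. Every partial sum is at most
$B(\epsilon,\epsilon,r)\|r^{-\dd}\psi\|$ in modulus. By (\ref{dagger}),
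$w^\dagger=(\delta r/2)^{\dd}u'$ with $\|u'\|\le C$. Hence
\[
r^{-\dd}\psi=\BY\bigl(\delta^{\dd}((1+y)/2)^{\dd}u';\lambda\bigr)
\delta^{\dd}4^{-\dd}u,
\]
which has norm at most $CK_0$ by Proposition \ref{exp}. We have proved
\[
B(\epsilon/2,\epsilon,\delta r/4)^2\le CK_0B(\epsilon,\epsilon,r).
\]
By (\ref{dagger}) and logarithmic convexity,
\[
B(3\epsilon/4,3\epsilon/4,\delta r/8)\le C'B(\epsilon,\epsilon,r)^{1/2},
\]
with $C'$ independent of $\epsilon$ and $r$.

Let $\epsilon_n=(3/4)^n\epsilon_0$ and $r_n=(\delta/8)^nr_0$. By induction,
\[
B(\epsilon_n,\epsilon_n,r_n)\le K=\max(C'^2,B(\epsilon_0,\epsilon_0,r_0))
\]
for all $n$. Given $\epsilon\le\frac12$, the least $n$ with
$\epsilon_n\le\epsilon$ is $O(\log(1/\epsilon))$. For this $n$ we have
$r_n\ge\epsilon^A$, with $A$ independent of $\epsilon$.
\end{proof}

\begin{cor}[Polynomial energy bounds]\label{poly}
Let $u\in F_{(h,\bar h)}$ and $p=A(h+\bar h)$. For $E\ge2$,
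\begin{equation}\label{poly1}
\|P_{\le E}\BY(u;1)P_{\le E}\|\le e^2KE^p\|u\|.
\end{equation}
Consequently $\|\BY_{l,r}(u)v\|\le C_u(1+|l|+|r|)^p\|(1+\dd)^pv\|$ for all
$l,r\in\R$ and $v\in F$.
\end{cor}

\begin{proof}
Take $\epsilon=1/E$. The operator $\BY_{l,r}(u)$ is a sum of blocks of
$\BY(u;1)$ with orthogonal domains and orthogonal ranges, and (\ref{poly1})
applies to each block.
\end{proof}

\section{A construction of the full field algebra}

For $s>0$, let $\HH_s\subset\overline F$ be the Hilbert space with norm
$\|\psi\|_s=\|s^{-\dd}\psi\|$. Let $s<s'$. By (\ref{linear}), the Virasoro
operators are bounded from $\HH_s$ to $\HH_{s'}$. By (\ref{small}), so is
$e^{T(b)}$ for small $|b|$. On $\overline F$, the operator $e^{T(b)}$ is
defined for all $b$. Following \cite{HK}, we let $\bar z$ become an
independent variable $\zeta$:
\[
\BY_{\rm an}(u;z,\zeta)=z^{L^L(0)}\zeta^{L^R(0)}\,
\BY(z^{-L^L(0)}\zeta^{-L^R(0)}u;1)\,z^{-L^L(0)}\zeta^{-L^R(0)}.
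\]
This is a function of $\log z$ and $\log\zeta$. It equals $\BY(u;z)$ when the
two logarithms are conjugate.

\begin{lemma}\label{bilinear}
Let $s<|z|<s'$. For sufficiently small $r>0$, the map
$(u,v)\mapsto\BY(u;z)v$ extends to a bounded bilinear map
$\HH_r\times\HH_s\to\HH_{s'}$. Both $r$ and the bound are locally uniform in
$z$. For fixed $u\in F$, the operator $\BY(u;z):\HH_s\to\HH_{s'}$ is real
analytic in $z$.
\end{lemma}

\begin{proof}
The bounds follow from Theorem \ref{energy}, (\ref{scale}) and the unitarity
of rotations. Since $L^L(0)$ and $L^R(0)$ are both nonnegative, the same
theorem bounds $\BY_{\rm an}(u;z,\zeta):\HH_s\to\HH_{s'}$ locally uniformly
for $s<|z|,|\zeta|<s'$. Its matrix elements on $F$ are holomorphic, so it is
holomorphic in operator norm.
\end{proof}

For $|z_1|>\dots>|z_n|\ge0$, we can now define
\begin{equation}\label{radial}
m^0(u;z)=\BY(u_1;z_1)\cdots\BY(u_{n-1};z_{n-1})e^{T(z_n)}u_n.
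\end{equation}
It lies in $\HH_s$ for $s>|z_1|$ and is real analytic in $z$. This includes
$z_n=0$: for homogeneous $u_n$, the terms of the power series $e^{T(z_n)}u_n$
are orthogonal, and its sum is $\BY(u_n;z_n)\one$. We extend $m^0$
symmetrically to all configurations with distinct moduli. If the distances
$|z_j-b|$ are distinct, put
\[
m^b(u;z)=e^{T(b)}m^0(u;z_1-b,\dots,z_n-b)\in\overline F.
\]
Its components are real analytic in $(b,z)$. By (\ref{comm}) with $n=-1$, it
is locally constant in $b$.

\begin{prop}\label{centre}
The vector $m^b(u;z)$ is independent of $b$.
\end{prop}

\begin{proof}
First let $n=3$. On the connected open set of $(b,z)$ with
$|z_1-b|>|z_2-b|>|z_3-b|$, we have
\begin{equation}\label{three}
(w,m^b(u;z))=S([w,J],[u_1,z_1],[u_2,z_2],[u_3,z_3]).
\end{equation}
Indeed, this holds for $b=z_3$ by the definition of $S$. It holds nearby by
local constancy, and everywhere by real analyticity. Since $S$ is symmetric,
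the case $n=3$ follows.

In general, by continuity, we may assume that the perpendicular bisectors of
the pairs of points are distinct lines. It suffices to compare the two sides
of one line near a point which lies on no other line and differs from all
$z_j$. We translate this point to $0$ and relabel, so that
\[
|z_1|>\dots>|z_j|=|z_{j+1}|>\dots>|z_n|>0.
\]
Choose $0<s_1<s_2<|z_j|<s_3<s_4$ such that no other modulus lies in
$[s_1,s_4]$. Let $\beta\in\HH_{s_1}$ be the vector (\ref{radial}) for
$z_{j+2},\dots,z_n$, or $\one$ if there are no such points. For $w\in F$,
\[
\alpha(\psi)=(w,\BY(u_1;z_1)\cdots\BY(u_{j-1};z_{j-1})\psi)
\]
is a continuous functional on $\HH_{s_4}$. For small $b$ with
$|z_j-b|>|z_{j+1}-b|$, let
\[
O^b=e^{T(b)}\BY(u_j;z_j-b)\BY(u_{j+1};z_{j+1}-b)e^{-T(b)}.
\]
On the other side of the line, define $O^b$ with the two vertex operators
exchanged. In both cases $O^b$ is a composition of bounded maps
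$\HH_{s_1}\to\HH_{s_2}\to\HH_{s_3}\to\HH_{s_4}$.

By local constancy, translating the inner points by $-b$ changes $\beta$ into
$e^{-T(b)}\beta$. Local constancy for the outer points together with an
insertion $[\psi,b]$, as the centre moves from $b$ to $0$, gives
\[
(w,e^{T(b)}\BY(u_1;z_1-b)\cdots\BY(u_{j-1};z_{j-1}-b)\psi)
=\alpha(e^{T(b)}\psi)
\]
for $\psi\in F$, and hence for $\psi\in\HH_{s_3}$. Therefore
$(w,m^b(u;z))=\alpha(O^b\beta)$.

For $v\in F$ we have $O^bv=m^b(u_j,u_{j+1},v;z_j,z_{j+1},0)$, which is
independent of $b$ by the case $n=3$. Since $F$ is dense in $\HH_{s_1}$, the
operator $O^b$ is independent of $b$.
\end{proof}

Every configuration admits a centre $b$. So $m_n=m^b$ defines symmetric, real
analytic, $\overline F$-valued maps on all configurations of distinct points.
For a tuple $x$ of insertions $[u_j,z_j]$, we write $m(x)=m_n(u;z)$. Formula
(\ref{ward}) holds for distinct moduli by (\ref{comm}), and for all $x$ by
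continuity.

\begin{prop}[Reflection positivity]\label{rp}
For every $n$, the function $S(x)=(\one,m(x))$ extends to insertions on the
sphere, with the properties in Proposition \ref{four}, and
$S([w,J],x)=(w,m(x))$. If $x$ and $y$ are tuples of insertions in $\D$, then
$m(x),m(y)\in\HH$ and {\rm(\ref{pairing})} holds.
\end{prop}

\begin{proof}
Invariance under affine maps, conjugation by $\sigma$ and the derivative
property follow from the construction. For distinct nonzero moduli, repeated
use of (\ref{adj}), extended by continuity to the spaces $\HH_s$, gives
\[
(w,m(x))=(\one,m(Jx,[w,0])).
\]
By continuity this holds whenever the points are nonzero. With $w=\one$ it
gives invariance under $J$. Thus $S$ is invariant under all M\"obius maps which
keep the points finite, and it extends to the sphere. The displayed formula
then says that $S([w,J],x)=(w,m(x))$.

In the same way, (\ref{adj}) gives (\ref{pairing}) when each of $x$ and $y$
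has distinct nonzero moduli. Suppose that such tuples $x^{(k)}$ converge to an
arbitrary tuple $x$ in $\D$. By (\ref{pairing}) and the continuity of $S$, the
sequence $m(x^{(k)})$ is Cauchy in $\HH$. Its limit has the same components as
$m(x)$. This proves the remaining assertions.
\end{proof}

In particular, for $x$ in $\D$ and $y$ outside $\overline\D$,
\[
S(y,x)=\langle m(\iota y),m(x)\rangle
=\lim_{E\to\infty}S(y,[P_{\le E}m(x),0]).
\]
Now take pairwise disjoint closed discs with centres $a_j$ and radii $r_j$.
Let $x^{(j)}$ be a tuple in the interior of the $j$-th disc, and let $y$ lie
outside all the discs. Then $\Psi_j=m(x^{(j)}-a_j)$ belongs to $\HH_{r_j}$.
Applying the last formula to one disc at a time, we get
\begin{multline}\label{iterated}
S(y,x^{(1)},\dots,x^{(k)})\\
=\lim_{E_1\to\infty}\cdots\lim_{E_k\to\infty}
S\bigl(y,[P_{\le E_1}\Psi_1,a_1],\dots,[P_{\le E_k}\Psi_k,a_k]\bigr).
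\end{multline}

To replace this iterated limit by an absolutely convergent series, we need a
bound in all the discs at once. For one insertion at $0$, the next lemma is a
case of the boundedness of annuli. Deducing such bounds from the energy
inequality is an idea used in \cite{HT1}.

\begin{lemma}\label{univalent}
Let $f$ be univalent near $\overline\D$, with $f(\overline\D)\subset\D$. There
is a constant $C_f$ such that $\|m(fx)\|\le C_f\|m(x)\|$ for all tuples $x$ of
insertions in $\D$. In particular, if $f(0)=0$, then $R(f)$ is bounded.
\end{lemma}

\begin{proof}
Automorphisms of $\D$ preserve $\|m(x)\|$, by Proposition \ref{rp}. So we may
assume that $f(0)=0$ and $f'(0)>0$. For some $s>1$, $f$ is a univalent
self-map of $s\D$. By L\"owner's theorem (\cite{Lo}; see
\cite[Chapter III]{Go}), $f$ is a locally uniform limit of maps $f_\tau$
obtained by solving
\[
\partial_tf_t=-f_t\,p_t(f_t),\qquad f_0(z)=z,\qquad
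p_t(z)=\frac{k(t)+z}{k(t)-z},
\]
where $k$ is continuous and $|k|=s$. Here $f_\tau'(0)=e^{-\tau}$ and
$|f_t(z)|\le|z|$.

Let $N(t)=\|m(f_tx)\|^2=S(\iota f_tx,f_tx)$, and let $W_t$ be the stress
tensor of these insertions. By symmetry, the reflected insertions contribute
as much to $dN/dt$ as those in $\D$. So (\ref{stress}) and Lemma \ref{qei}
give
\[
\frac{dN}{dt}=-2\Av\bigl((\re p_t)z^2W_t\bigr)\le C_sN(t),
\]
where $C_s$ depends only on $s$ and $c$. Hence
$N(\tau)\le f_\tau'(0)^{-C_s}N(0)$. This passes to the limit by the continuity
of $S$.
\end{proof}

\begin{thm}\label{discs}
Let $B_1,\dots,B_k\subset s\D$ be pairwise disjoint closed discs, with centres
$z_j$ and radii $r_j$. Then $m_k(\,\cdot\,;z_1,\dots,z_k)$ extends to a bounded
multilinear map
\[
\HH_{r_1}\times\dots\times\HH_{r_k}\to\HH_s.
\]
\end{thm}

\begin{proof}
We may assume that $s=1$. We use Lemma \ref{univalent} to reduce to small
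discs near the boundary, each of which can be fused with its mirror image.

Choose slightly larger open discs $B_j^+$ concentric with the $B_j$, and
another open disc $B_0$, all with disjoint closures in $\D$. Join $B_0$ to
each $B_j^+$ by disjoint smooth arcs, which otherwise avoid the closed discs
and meet the circles radially. Let $e_j\in\partial B_0$ be their endpoints.
For small $\eta$, the union $\Omega_\eta$ of the open discs and the
$\eta$-neighbourhoods of the arcs is simply connected. Let
$\chi_\eta:\Omega_\eta\to\D$ be the Riemann map normalized at the centre of
$B_0$.

By Carath\'eodory's kernel theorem and Schwarz reflection, $\chi_\eta$
converges as $\eta\to0$ to the affine map $\chi_0:B_0\to\D$, uniformly on
compact subsets of $\overline{B_0}\setminus\{e_1,\dots,e_k\}$. A small
circular crosscut of $B_0$ around $e_j$ separates $B_j^+$ from the centre of
$B_0$ once $\eta$ is small. It follows that $\chi_\eta(z_j)\to\chi_0(e_j)$,
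and these limits are distinct points of the unit circle. By the Schwarz--Pick
lemma on $B_j^+$, the set $\chi_\eta(B_j)$ lies within a hyperbolic distance
of $\chi_\eta(z_j)$ which is bounded independently of $\eta$.

After relabelling, fix a M\"obius map $\nu$ of $\D$ onto the upper half-plane
sending the $\chi_0(e_j)$ to real numbers $b_1>\dots>b_k>0$. Put
$f(z)=\chi_\eta^{-1}(s'z)$, where $s'<1$ is sufficiently close to $1$,
depending on $\eta$. Write $\nu f^{-1}(z_j)=a_j+iy_j$. By the last paragraph,
there is a $q<1$, independent of $\eta$, such that
\[
\nu f^{-1}(B_j)\subset g_j(\D),\qquad
g_j=a_j+y_jg,\qquad g(t)=i\,\frac{1+qt}{1-qt},
\]
and we can make $a_j+iy_j$ as close to $b_j$ as we please.

The maps $f$ and $f_j(t)=g_j^{-1}\nu f^{-1}(z_j+r_jt)$ satisfy the hypothesis
of Lemma \ref{univalent}, and $f_j(0)=0$. For $u_j\in F$, put $v_j=R(f_j)u_j$
and $x_j=[v_j,g_j]$. Then $[r_j^{\dd}u_j,z_j]=f\nu^{-1}x_j$. So
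$\|v_j\|\le C\|u_j\|$, and
\begin{equation}\label{reduce}
\|m_k(r_1^{\dd}u_1,\dots,r_k^{\dd}u_k;z)\|^2
\le C\|m(\nu^{-1}x)\|^2=C\,S(x_1,\sigma x_1,\dots,x_k,\sigma x_k).
\end{equation}
Here $C$ may depend on $\eta$. It suffices to bound the last expression by a
constant times $\prod\|v_j\|^2$ for one value of $\eta$.

Let $\Pi(v)=m([v,g],\sigma[v,g])$. Applying the map $(z-i)/(z+i)$ to three
insertions gives
\[
(w,\Pi(v))=\langle q^{\dd}v,\BY(R(g_0)w;1)q^{\dd}v\rangle,\qquad
g_0(t)=\frac{-2it}{1+it}.
\]
By Theorem \ref{energy}, this is at most $K\|r^{-\dd}R(g_0)w\|\,\|v\|^2$ in
modulus, for some $r>0$ depending on $q$. By (\ref{mobius}), the operator
$r^{-\dd}R(g_0)s_0^{-\dd}$ is bounded for large $s_0$. Hence
\begin{equation}\label{pair}
\|\Pi(v)\|_{s_0}\le C'\|v\|^2,
\end{equation}
with $s_0$ independent of $\eta$.

Since the $b_j$ have distinct moduli, Lemma \ref{bilinear} gives an $r_*>0$
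such that $S([\psi_1,a_1],\dots,[\psi_k,a_k])$ is a bounded multilinear form
on $\HH_{r_*}^k$, for all $(a_j)$ near $(b_j)$. Choose $\eta$ so that $(a_j)$
is this near, $y_js_0\le r_*$, and the closed discs of radius $2y_j$ about the
$a_j$ are disjoint. Apply (\ref{iterated}) to the pairs $(x_j,\sigma x_j)$,
for which $\Psi_j=y_j^{\dd}\Pi(v_j)$. By (\ref{pair}),
$\|\Psi_j\|_{r_*}\le C'\|v_j\|^2$. This gives the required bound in
(\ref{reduce}).
\end{proof}

\begin{thm}\label{main}
Let $F$ be a unitary full vertex operator algebra.
\begin{enumerate}
\item Under the condition {\rm(\ref{sep})}, the identity {\rm(\ref{conv})}
holds. When its terms are grouped according to the integer parts of the
$h_j+\bar h_j$, the series converges absolutely in $\HH_s$ for large $s$.
\item If $\Tr q^{\dd}<\infty$ for $0<q<1$, the series converges absolutely
without grouping. In this case $(F,m,\one,\omega^L,\omega^R)$ is a conformal
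full field algebra with nondegenerate invariant bilinear form $(\cdot,\cdot)$.
It is the only one with full vertex operator map $\BY$.
\end{enumerate}
\end{thm}

\begin{proof}
By (\ref{sep}), we can choose $r_j>r_j'>\max_p|z_p^{(j)}|$ such that the closed
discs of radius $r_j$ about the $a_j$ are disjoint. Let $s\D$ contain them.
Then $\Psi_j\in\HH_{r_j'}$ by Proposition \ref{rp}. By Theorem \ref{discs} and
(\ref{iterated}) with $y=[w,J]$, the right-hand side of (\ref{conv}) is the
value at $(\Psi_1,\dots,\Psi_k)$ of the bounded extension of
$m_k(\,\cdot\,;a)$.

The part of $\Psi_j$ with total weight in $[n,n+1)$ has norm at most
$(r_j'/r_j)^n\|\Psi_j\|_{r_j'}$ in $\HH_{r_j}$. This proves the first part.
By the Cauchy--Schwarz inequality,
\[
\sum_{h,\bar h}\|P_{h,\bar h}\Psi_j\|_{r_j}
\le\|\Psi_j\|_{r_j'}\bigl(\Tr(r_j'/r_j)^{2\dd}\bigr)^{1/2},
\]
which gives the convergence property in the second part.

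The other requirements on the $m_n$ are clear from (\ref{radial}) for distinct
moduli, and hold everywhere by continuity. The grading, bracket and derivative
axioms of \cite{HK} are contained in Definition \ref{def} and (\ref{comm}).
Finally, in any full field algebra with full vertex operator map $\BY$, the
case $k=2$, $l_1=1$ of (\ref{conv}) gives (\ref{radial}) by induction.
Symmetry and continuity then determine all the $m_n$.
\end{proof}

\section{Full field algebras and Wightman fields}

We now restrict the independent variables $z$ and $\zeta$ to the unit circle.
On the Lorentzian cylinder $M=\R\times\R/2\pi\Z$, with coordinates
$x=(t,\theta)$, put $x^\pm=t\pm\theta$. Let $u\in F_{(h,\bar h)}$ be
quasi-primary, that is, $L^L(1)u=L^R(1)u=0$. Define a form on $F$ by
\[
\phi_u(x)=e^{ihx^++i\bar hx^-}\BY_{\rm an}(u;e^{ix^+},e^{ix^-})
=U(x)\BY(u;1)U(x)^{-1},
\]
where $U(x)=e^{ix^+L^L(0)+ix^-L^R(0)}$. For $f\in C_c^\infty(M)$, put
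$\phi_u(f)=\int f(x)\phi_u(x)\,dx$.

Let $\mathcal G$ be the product of two copies of the universal cover of the
M\"obius group of the circle, acting on $x^+$ and $x^-$. Under the operators
$L^L(n)$, $L^R(n)$ with $|n|\le1$, the space $F$ is an orthogonal sum of
modules generated by quasi-primary vectors. These integrate to a unitary
representation $U$ of $\mathcal G$ on $\HH$ with positive energy. By
(\ref{linear}), its space of smooth vectors is the intersection $\HH^\infty$
of the domains of the powers of $\dd$.

\begin{thm}\label{wightman}
For every unitary full vertex operator algebra, the fields $\phi_u$ satisfy
the Wightman axioms on $M$:
\begin{enumerate}
\item $(f,\psi)\mapsto\phi_u(f)\psi$ is a separately continuous map
$C_c^\infty(M)\times\HH^\infty\to\HH^\infty$, and
$\phi_u(f)^*\supset(-1)^{h-\bar h}\phi_{\Theta u}(\bar f)$.
\item For $g=(g_+,g_-)\in\mathcal G$, as distributions,
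\[
U(g)\phi_u(x)U(g)^{-1}=g_+'(x^+)^h\,g_-'(x^-)^{\bar h}\,\phi_u(gx).
\]
\item $\phi_u(f_1)$ and $\phi_v(f_2)$ commute on $\HH^\infty$ when the supports
of $f_1$ and $f_2$ are spacelike separated.
\item The vector $\one$ is cyclic, and spans the $\mathcal G$-invariant
vectors.
\end{enumerate}
\end{thm}

\begin{proof}
Let $E_n$ be the projection onto total weights in $[n,n+1)$, and let
$X=E_k\BY(u;1)E_n$. By (\ref{poly1}), $\|X\|\le C(1+k+n)^p$. In
\[
e^{it\dd}Xe^{-it\dd}=e^{it(k-n)}\cdot e^{it(\dd-k)}Xe^{-it(\dd-n)},
\]
the $j$-th derivative of the second factor has norm at most $2^j\|X\|$.
Integrating by parts in $t$ gives, for every $N$,
\[
\|E_k\phi_u(f)E_n\|\le C_N(1+k+n)^p(1+|k-n|)^{-N}
\sum_{j\le N}\|\partial_t^jf\|_{L^1}.
\]
This proves the continuity. The formula for the adjoint is (\ref{inv}).

For $|n|\le1$, (\ref{comm}) reads
$[L^L(n),\phi_u(x)]=e^{inx^+}(-i\partial_++nh)\phi_u(x)$, and similarly for
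$L^R(n)$. After smearing, these identities extend to $\HH^\infty$ by
continuity. They say that, along a one-parameter subgroup $g$ of $\mathcal G$,
the smeared field
$g_+'(x^+)^hg_-'(x^-)^{\bar h}U(g)^{-1}\phi_u(gx)U(g)$ has derivative zero.
This proves covariance.

For locality, let $a,b\in F$ be homogeneous. By Axiom 5 and the nonnegativity
of both weights, the series over intermediate states
\[
G_1(x)=\langle b,\phi_u(x)\phi_v(0)a\rangle,\qquad
G_2(x)=\langle b,\phi_v(0)\phi_u(x)a\rangle
\]
converge to holomorphic functions of $(x^+,x^-)$ for $\im x^\pm<0$ and for
$\im x^\pm>0$, respectively. Up to translation, their boundary values give the
two products of smeared fields. To see this, insert $e^{-\epsilon\dd}$ between
the fields and let $\epsilon\to0$. In the same way, the series
\[
G_3(x)=e^{ihx^++i\bar hx^-}\bigl\langle b,
\BY\bigl(\BY_{\rm an}(u;e^{ix^+}-1,e^{ix^-}-1)v;1\bigr)a\bigr\rangle,
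\]
with principal logarithms, is holomorphic on the convex domain
\[
V=\{|x^\pm|<\tfrac12,\ \re x^+>0>\re x^-\}.
\]
By crossing symmetry, $G_3$ agrees with $G_1$ and $G_2$, where they are
defined, on the maximal totally real plane $x^-=-\overline{x^+}$. It therefore
agrees with them on the intersections of $V$ with their domains. So the
commutator vanishes when the difference of the two points is a real point of
$V$.

Two points of $M$ are spacelike separated exactly when they have lifts with
$0<x_1^+-x_2^+<2\pi$ and $0<x_2^--x_1^-<2\pi$. The group $\mathcal G$ is
transitive on such pairs, so covariance gives locality.

Finally, the Fourier coefficients of $\phi_u(x)\one$ are nonzero multiples of
the vectors $L^L(-1)^jL^R(-1)^ku$, and these span $F$ as $u$ varies. This
gives cyclicity. An invariant vector is annihilated by $\dd$, and so lies in
$\C\one$.
\end{proof}

\begin{rema}
The diamond $|x^\pm|<\pi$ is conformally equivalent to Minkowski space.
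Schwartz functions there, multiplied by the conformal factors, extend by zero
to elements of $C_c^\infty(M)$. Thus all $n$-point Wightman functions on
Minkowski space are tempered distributions. By construction, they are boundary
values of the continuations of the Euclidean correlation functions to
independent $z_j$ and $\zeta_j$.
\end{rema}

\end{document}
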